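\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathcal{P}}
\newcommand\SL{\operatorname{SL}}
\newcommand\disp{\operatorname{disp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\DiffR{\operatorname{Diff}^\infty_+(\mathbb{R})}

\begin{document}

\title[Kazhdan groups in $\DiffR$]{Kazhdan groups of smooth diffeomorphisms of the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable group of orientation preserving $C^\infty$ diffeomorphisms of the real line lies in a finitely generated group of such diffeomorphisms with Kazhdan's property~(T). The larger group can be chosen to have the fixed point property on all super-reflexive Banach spaces. It follows that the line is the only connected one-manifold on which an infinite Kazhdan group acts faithfully and smoothly.
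\end{abstract}

\maketitle

\section{Introduction}
A countable discrete group has \emph{property (T)}, or is a \emph{Kazhdan group}, if each of its actions by affine isometries on a real Hilbert space has a fixed point. This agrees with Kazhdan's definition by the Delorme--Guichardet theorem~\cite[Theorem 2.12.4]{BHV}.

We write $\DiffR$ for the group of increasing $C^\infty$ diffeomorphisms of the line. Navas~\cite{Navas02} proved that a Kazhdan group of smooth diffeomorphisms of the circle is finite. For the line, the existence of an infinite Kazhdan group acting faithfully has been an open problem, even for actions by homeomorphisms; see~\cite{NavasBook}, \cite[\S1]{Navas18} and~\cite[\S1.3]{MBT}. We settle the problem in class $C^\infty$.

\begin{thm}\label{t:main}
Every countable subgroup of $\DiffR$ is contained in a finitely generated subgroup of $\DiffR$ with property (T). In particular, $\DiffR$ contains infinite Kazhdan groups.
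\end{thm}

Recall that a Banach space is \emph{super-reflexive} if it has an equivalent uniformly convex norm. Examples are the $L^p$ spaces with $1<p<\infty$. An affine action on a Banach space is \emph{uniformly bounded} if the operator norms of its linear parts are bounded. We will prove Theorem~\ref{t:main} in the following stronger form.

\begin{thm}\label{t:banach}
Every countable subgroup of $\DiffR$ is contained in a finitely generated group $G\le\DiffR$ such that every uniformly bounded affine action of $G$ on a super-reflexive Banach space has a fixed point.
\end{thm}

Together with the theorem of Navas and the stability theorem of Thurston~\cite{ThurstonStab}, Theorem~\ref{t:main} determines which connected one-manifolds carry smooth actions of infinite Kazhdan groups.

\begin{cor}\label{c:one}
Let $M$ be a connected one-manifold, possibly with boundary. Some infinite Kazhdan group acts faithfully on $M$ by $C^\infty$ diffeomorphisms if and only if $M$ is diffeomorphic to $\R$.
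\end{cor}

If one forgets the smooth structure and compactifies the line, one obtains affirmative answers to Questions 2 and 3 of~\cite{Navas18}, which ask for infinite Kazhdan groups of homeomorphisms of the circle and of the interval. The resulting action on the circle has a global fixed point.

In dimension two, Lee and Miller~\cite[Theorem 1.5]{LeeMiller} recently proved Zimmer's conjecture that a smooth area preserving action of a Kazhdan group on a closed surface has finite image. The corresponding statement for the plane is false.

\begin{cor}\label{c:plane}
Some infinite Kazhdan group acts faithfully on $\R^2$ by area preserving $C^\infty$ diffeomorphisms.
\end{cor}

Since the countable group in Theorem~\ref{t:main} is arbitrary, Kazhdan subgroups of $\DiffR$ can be large both topologically and algebraically.

\begin{cor}\label{c:dense}
There is a Kazhdan subgroup of $\DiffR$ which is dense in the compact-open $C^\infty$ topology and contains a copy of every finitely generated right-angled Artin group.
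\end{cor}

\subsection{Notes and references}
The earlier results on this problem that we know of are obstructions. The theorem of Navas holds for $C^{1+\alpha}$ diffeomorphisms of the circle with $\alpha>1/2$. It was extended to piecewise smooth actions by Lodha, Matte Bon and Triestino~\cite{LMT} and by Cornulier~\cite{Cornulier}. On the line, Witte Morris~\cite{Witte} excluded the finite index subgroups of $\SL_n(\Z)$ for $n\ge3$, and Deroin and Hurtado~\cite{DH} excluded irreducible lattices in higher rank semisimple Lie groups with finite center. Matte Bon and Triestino~\cite{MBT} showed that their groups of piecewise linear homeomorphisms of flows have no infinite Kazhdan subgroups.

Our construction relies on the fact that diffeomorphisms supported in a locally finite family of disjoint intervals can be multiplied together with no control on their derivatives. Baik, Kim and Koberda~\cite{BKK} used this fact to embed right-angled Artin groups in $\DiffR$, devoting one interval to each word. Le Roux and Mann~\cite{LM} used it to prove that $\DiffR$ is strongly distorted, so that the terms of any sequence of diffeomorphisms are short words in some finite set. Lemma~\ref{l:store} below is a variant of their theorem, and its commutator identities are of the kind found in~\cite{Avila,CF,LM}. The new feature is that the sequence may depend on one of the generators being constructed.

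The words which we shorten are obtained by the derandomized squaring of Rozenman and Vadhan~\cite{RV}. The idea of forcing property (T) by relations modeled on expanders goes back to Gromov~\cite{Gromov} and \.Zuk~\cite{Zuk}. For Banach spaces we use the expanders supplied by a theorem of Oppenheim~\cite{Oppenheim}. For Theorem~\ref{t:main} alone, the classical property (T) of $\SL_3(\Z)$ is enough.

We shorten words only in a subgroup which fixes every integer. By Thurston stability, such a subgroup cannot itself be an infinite Kazhdan group, and we obtain only almost fixed points for it. Lemma~\ref{l:patch} passes from such subgroups to the whole group. It may be compared with the arguments of Shalom~\cite{Shalom} and Mimura~\cite{Mimura}, which combine genuine fixed points of subgroups by minimizing a distance.

\section{Finding almost fixed points}
All Banach spaces are real. If a group $G$ acts on a Banach space $X$ and $S\subset G$ is finite, we put
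\[\disp_S(x)=\max_{s\in S}\norm{sx-x}.\]
Word length with respect to $S\cup S^{-1}$ is denoted by $\abs{\cdot}_S$. For an isometric action we have $\norm{hx-x}\le\abs{h}_S\disp_S(x)$.

A Banach space is \emph{uniformly convex} if for each $\epsilon>0$ there is $\delta(\epsilon)\in(0,1)$ such that
\[\norm{v},\norm{w}\le\rho\ \text{ and }\ \norm{v-w}\ge\epsilon\rho\quad\text{imply}\quad\norm{(v+w)/2}\le(1-\delta(\epsilon))\rho.\]
Day~\cite{Day} proved that if $X$ is uniformly convex, then so is $\ell^2(X)$. For a finite set $V$, we give functions $f\colon V\to X$ the norm
\[\norm{f}=\Bigl(\frac1{\abs V}\sum_{v\in V}\norm{f(v)}^2\Bigr)^{1/2}.\]
All these function spaces embed linearly and isometrically in $\ell^2(X)$. Hence one function $\delta$, depending only on $X$, serves for all of them.

A \emph{list} is a finite family of group elements with repetitions allowed. Sizes and averages are taken with multiplicity. A list is \emph{symmetric} if each element occurs as often as its inverse. Let $E$ be the symmetric list in $\SL_3(\Z)$ which consists of the twelve elementary matrices $I\pm E_{ij}$ and four copies of the identity. For $\ell\ge1$, let $B_\ell$ be the list of all products of $2\ell$ entries of $E$. It is symmetric and has size $2^{8\ell}$. We put $Q_m=\SL_3(\Z/2^m\Z)$ for $m\ge1$. Since $\abs{Q_m}=168\cdot2^{8(m-1)}$, we have
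\begin{equation}\label{e:size}
\abs{Q_m}\cdot\abs{B_\ell}=\abs{Q_{m+\ell}}.
\end{equation}
For $f\colon Q_m\to X$, let $A_\ell f(u)$ be the average of $f(ub)$ over $b\in B_\ell$.

\begin{lem}\label{l:mix}
Let $X$ be uniformly convex and let $\lambda>0$. There is $\ell\ge1$ such that $\norm{A_\ell f}\le\lambda\norm f$ for every $m$ and every $f\colon Q_m\to X$ of mean zero.
\end{lem}
\begin{proof}
By~\cite[Theorem 1.2]{Oppenheim}, a linear isometric representation of $\SL_3(\Z)$ on a super-reflexive space with no nonzero invariant vectors has no almost invariant vectors. We apply this to right translation on the $\ell^2$ sum, over all $m$, of the spaces of mean zero functions $Q_m\to X$. There are no nonzero invariant vectors, because $\SL_3(\Z)$ maps onto each $Q_m$. As $E$ generates $\SL_3(\Z)$, we obtain $\kappa>0$ such that each mean zero function $f$, on any $Q_m$, satisfies $\norm{f(\cdot\,e)-f}\ge\kappa\norm f$ for some $e\in E$. For this $e$ we have $\norm{f+f(\cdot\,e)}\le2(1-\delta(\kappa))\norm f$. The identity also occurs in $E$, so
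\[\Bigl\|\frac1{16}\sum_{e\in E}f(\cdot\,e)\Bigr\|\le\Bigl(1-\frac{\delta(\kappa)}8\Bigr)\norm f.\]
This averaging operator preserves mean zero functions, and $A_\ell$ is its $2\ell$-th power.
\end{proof}

Let $\F_d$ be the free group on $d$ letters. The sequence of words in the next lemma depends only on $d$, which will allow us to choose it before choosing the group.

\begin{lem}\label{l:words}
For each $d\ge1$ there is a sequence $w_1,w_2,\ldots$ in $\F_d$ with the following property. Let $G$ be generated by a finite set $S$, and suppose that $h_1,\ldots,h_d\in G$ satisfy
\[\sup_{j\ge1}\frac{\abs{w_j(h_1,\ldots,h_d)}_S}{\log(2j)}<\infty.\]
Let $G$ act by affine isometries on a uniformly convex Banach space $X$. Then there are $L>0$ and $\theta\in(0,1)$ such that for every $x\in X$ and every integer $k\ge1$, some $z\in X$ satisfies
\[\norm{z-x}\le Lk^2\disp_S(x),\qquad\disp_{\{h_1,\ldots,h_d\}}(z)\le Lk\theta^k\disp_S(x).\]
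\end{lem}
\begin{proof}
We first define the words. Fix $m_0$ with $\abs{Q_{m_0}}\ge2d$. Let $T_0$ be the list of size $\abs{Q_{m_0}}$ in $\F_d$ which consists of the letters, their inverses, and copies of the identity. For each $\ell\ge1$ we define symmetric lists $T_k=T_k^\ell$ of size $\abs{Q_{m_0+k\ell}}$ by induction on $k$. Index $T_k$ in any way as $(t_u)_{u\in Q}$, where $Q=Q_{m_0+k\ell}$, and put
\[T_{k+1}=\bigl(t_u^{-1}t_{ub}\bigr)_{(u,b)\in Q\times B_\ell}.\]
This list has the required size by~\eqref{e:size}. It is symmetric, since replacing $(u,b)$ by $(ub,b^{-1})$ inverts the corresponding entry.

Write the lists $T_0^\ell,T_1^\ell,\ldots$ one after another, and let $w_{2^{\ell-1}(2i-1)}$ be the $i$-th term of the resulting sequence. As $\ell$ and $i$ vary, this defines each $w_j$ exactly once. The entries of $T_0^\ell,\ldots,T_k^\ell$ occur among the words $w_j$ with
\begin{equation}\label{e:index}
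j\le2^{\ell+1}\abs{T_0}\,2^{8\ell k}.
\end{equation}

Now suppose that an action is given, and let $\F_d$ act on $X$ through $h_1,\ldots,h_d$. Put
\[\delta_0=\delta(1/4),\qquad\lambda=\delta_0/2,\qquad\theta=\frac{1-\delta_0}{1-\lambda}<1,\]
and fix $\ell$ as in Lemma~\ref{l:mix}. For $v\in X$, let $N_k(v)$ be the root mean square of $\norm{tv-v}$ over $t\in T_k$. Let $M_k(v)=(v+\bar v)/2$, where $\bar v$ is the average of $tv$ over $t\in T_k$. We claim that
\begin{equation}\label{e:step}
N_k(M_k(v))\le\theta N_{k+1}(v).
\end{equation}

To prove the claim, consider the mean zero function $f(u)=t_uv-\bar v$ on $Q$. Since the action is affine and isometric, each $t\in T_k$ satisfies
\[tM_k(v)-M_k(v)=\tfrac12(tv-\bar v)+\tfrac12(t\bar v-v),\qquad\norm{t\bar v-v}=\norm{t^{-1}v-\bar v}.\]
The symmetry of $T_k$ and Minkowski's inequality give $N_k(M_k(v))\le\norm f$.

Next, define two functions on $Q\times B_\ell$ by
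\[F(u,b)=f(u)-f(ub),\qquad F_0(u,b)=f(u)-A_\ell f(u).\]
We have $\norm F=N_{k+1}(v)$. Averaging over $b$ does not increase norms, and it sends both $F$ and $(F+F_0)/2$ to $F_0$. In particular $\norm{F_0}\le\norm F\le2\norm f$. Since $(F_0-F)(u,b)=f(ub)-A_\ell f(u)$, we also have
\[\norm{F_0-F}\ge(1-\lambda)\norm f\ge\tfrac14\norm F.\]
Uniform convexity now gives
\[(1-\lambda)\norm f\le\norm{F_0}\le\norm{(F+F_0)/2}\le(1-\delta_0)\norm F.\]
Thus $\norm f\le\theta N_{k+1}(v)$, and~\eqref{e:step} follows.

Finally, let $x$ and $k$ be given and put $r=\disp_S(x)$. By~\eqref{e:index} and the hypothesis on word lengths, every entry of $T_0,\ldots,T_k$ moves $x$ by at most $L_0kr$, where $L_0>0$ is independent of $x$ and $k$. Set $x_k=x$, and set $x_i=M_i(x_{i+1})$ for $i=k-1,\ldots,0$. For $t\in T_i$ we have
\[\norm{tx_{i+1}-x}\le\norm{x_{i+1}-x}+L_0kr.\]
Taking averages, $\norm{x_i-x}\le\norm{x_{i+1}-x}+L_0kr$. Hence $z=x_0$ satisfies $\norm{z-x}\le L_0k^2r$. By~\eqref{e:step},
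\[N_0(z)\le\theta^kN_k(x)\le L_0k\theta^kr.\]
Every letter occurs in $T_0$, so we may take $L=\abs{T_0}^{1/2}L_0$.
\end{proof}

We now combine almost fixed points of two subgroups. Here we use a quantitative form of uniform convexity, namely that for some $c>0$ and $p\ge2$ and for all $\rho>0$,
\begin{equation}\label{e:power}
\norm v,\norm w\le\rho\quad\text{implies}\quad\norm{(v+w)/2}\le\rho-c\rho^{1-p}\norm{v-w}^p.
\end{equation}

\begin{lem}\label{l:patch}
Let $G$ act by affine isometries on a Banach space $X$ satisfying~\eqref{e:power}. Let $K,C\subset G$ be finite and let $g\in G$. Assume that every element of $C$ commutes with every element of $g^{-i}Kg^i$, for all $i\ge1$. Suppose that $y,z\in X$, a number $\Delta>0$ and an integer $R\ge1$ satisfy
\[\norm{y-z}\le\Delta,\qquad\disp_{C\cup\{g\}}(y)\le\frac\Delta{R^2},\qquad\disp_{K\cup\{g\}}(z)\le\frac\Delta{R^2}.\]
Then there is $x'\in X$ such that
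\[\norm{x'-y}\le\Delta,\qquad\disp_{K\cup C\cup\{g\}}(x')\le c_1\Delta R^{-1/p},\]
where $c_1=\max\{3,\,2(3/c)^{1/p}\}$.
\end{lem}
\begin{proof}
Put $\eta=\Delta/R^2$. For $i,q\ge0$ consider the closed convex sets
\[Y_i=\{v\in X:\disp_{g^{-i}Kg^i}(v)\le(2R+1)\eta\},\qquad Z_q=Y_0\cap\cdots\cap Y_q.\]
We have $g^{-1}Y_i=Y_{i+1}$, and the commutation hypothesis shows that $C$ preserves $Y_i$ for $i\ge1$. The elements of $g^{-i}Kg^i$ are words of length at most $2i+1$ in $K\cup\{g\}$, so $z\in Z_R$. The numbers $r_q=\dist(y,Z_q)$ therefore satisfy
\[0\le r_0\le r_1\le\cdots\le r_R\le\Delta.\]
Choose $q\in\{1,\ldots,R\}$ with $r_q-r_{q-1}\le\Delta/R$. Let $x'$ be the point of $Z_q$ nearest to $y$, which exists by uniform convexity. Then $\norm{x'-y}\le\Delta$. Since $x'\in Y_0$, we have $\disp_K(x')\le3\Delta/R\le c_1\Delta R^{-1/p}$.

It remains to bound $\norm{sx'-x'}$ for $s\in C\cup\{g^{-1}\}$. Both $x'$ and $sx'$ lie in the convex set
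\[Z=Y_1\cap\cdots\cap Y_q=g^{-1}Z_{q-1}.\]
Both are within distance $\rho=r_q+\eta$ of $y$, and $0<\rho\le2\Delta$. On the other hand,
\[\dist(y,Z)=\dist(gy,Z_{q-1})\ge r_{q-1}-\eta\ge\rho-3\Delta/R.\]
The midpoint of $x'$ and $sx'$ belongs to $Z$. Applying~\eqref{e:power} to $x'-y$ and $sx'-y$, we get
\[c\norm{sx'-x'}^p\le3\rho^{p-1}\Delta/R\le3(2\Delta)^p/R,\]
which is the required bound.
\end{proof}

\section{Building a Kazhdan group}
From now on, a diffeomorphism is an element of $\DiffR$, and $[u,v]=uvu^{-1}v^{-1}$. A diffeomorphism $f$ has \emph{bounded displacement} if $\sup_x\abs{f(x)-x}<\infty$.

For $0<t<1/2$, let $\PP_t$ be the group of diffeomorphisms supported in $[t,1-t]+\Z$. An element $f\in\PP_t$ has \emph{components} $f_n$, $n\in\Z$, where $f_n$ agrees with $f$ on $[n,n+1]$ and is the identity elsewhere. Conversely, any diffeomorphisms $f_n$ supported in $[t,1-t]+n$ are the components of an element of $\PP_t$. Thus $\PP_t$ is an unrestricted direct product. We put $\tau(x)=x+1/2$, so that $\tau^{-1}\PP_{0.2}\tau$ consists of the diffeomorphisms supported in $[-0.3,0.3]+\Z$.

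The following facts are standard.

\begin{lem}\label{l:frag}
Every finitely generated subgroup of $\DiffR$ is conjugate in $\DiffR$ to a group whose elements have bounded displacement. Every diffeomorphism of bounded displacement lies in the group generated by $\PP_{0.2}$ and $\tau^{-1}\PP_{0.2}\tau$.
\end{lem}
\begin{proof}
Given a finite symmetric generating set, let $u(x)$ be the maximum of $x+1$ and the images of $x$ under the generators. Then $u$ is an increasing homeomorphism, and each generator $s$ satisfies $u^{-1}\le s\le u$. Consecutive points of the sequence $u^n(0)$, $n\in\Z$, are at least one apart, so there is a diffeomorphism sending $u^n(0)$ to $n$ for all $n$. After conjugation by it, each generator moves points by at most $2$.

For the second statement, suppose first that $f$ moves points by at most $0.04$. Then $f$ maps $[-0.25,0.25]+n$ into $(-0.3,0.3)+n$, and its restriction to the first interval extends to a diffeomorphism supported in the second. Let $h\in\tau^{-1}\PP_{0.2}\tau$ be the product of these extensions over $n\in\Z$. Then $h^{-1}f\in\PP_{0.2}$. For a general $f$ of bounded displacement, consider the diffeomorphisms $f^{(t)}(x)=(1-t)x+tf(x)$, where $0\le t\le1$. The map $f$ is the product of the $N$ maps $f^{(i/N)}\circ(f^{((i-1)/N)})^{-1}$, and for large $N$ each of these moves points by at most $0.04$.
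\end{proof}

We will use the fact that every compactly supported $C^\infty$ diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms. Perfectness of this group is due to Thurston~\cite{ThurstonPerf}, and the bound is due to Burago, Ivanov and Polterovich~\cite[Theorem 1.18]{BIP}; see also~\cite[\S4]{LM}.

The next lemma is where the noncompactness of the line enters. We construct a diffeomorphism $a$ from the origin outward, so that its components far from the origin record the values of prescribed words on the components already constructed.

\begin{lem}\label{l:store}
There is a set $\Phi$ of five diffeomorphisms of bounded displacement with the following property. For all $d\ge1$, all $h_1,\ldots,h_{d-1}\in\PP_{0.1}$ and every sequence $w_1,w_2,\ldots$ in $\F_d$, there is $a\in\PP_{0.2}$ such that each $w_j(h_1,\ldots,h_{d-1},a)$ lies in $\langle\Phi,a\rangle$ and
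\[\abs{w_j(h_1,\ldots,h_{d-1},a)}_{\Phi\cup\{a\}}\le32\log_2j+128.\]
\end{lem}
\begin{proof}
Put $J=[0.05,0.95]$, $J'=[0.01,0.99]$ and $\Omega=J'+\Z$. Choose $\beta_1,\beta_2\in\PP_{0.01}$, commuting with integer translations, such that
\[\beta_1(J)=[0.02,0.03],\qquad\beta_2(J)=[0.97,0.98].\]
If $f\in\PP_{0.05}$, then $[f,\beta_i]$ is the product of $f$ and a diffeomorphism supported in $\beta_i(J)+\Z$. The sets $J+\Z$, $\beta_1(J)+\Z$ and $\beta_2(J)+\Z$ are pairwise disjoint, so
\begin{equation}\label{e:double}
\bigl[[f,\beta_1],[\tilde f,\beta_2]\bigr]=[f,\tilde f]\qquad\text{for all }f,\tilde f\in\PP_{0.05}.
\end{equation}

Define $\sigma\colon\Z\to\Z$ by $\sigma(n)=n+1$ for $n\ge0$ and $\sigma(n)=n-1$ for $n<0$. The \emph{depth} of $n$ is the distance from $0$ to $[n,n+1]$. The map $\sigma$ is strictly increasing and raises depth by one. Fix pairwise disjoint nondegenerate closed intervals $I_0,I_1,I_2\subset[0.2,0.8]$. For $i=0,1,2$, choose a diffeomorphism $\phi_i$ such that
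\[\phi_i(J'+n)=I_i+\sigma(n)\qquad\text{for all }n\in\Z.\]
These maps have bounded displacement, as $\abs{\sigma(n)-n}=1$. We set
\[\Phi=\{\beta_1,\beta_2,\phi_0,\phi_1,\phi_2\}.\]

Enumerate the words
\[\phi_{i_1}\cdots\phi_{i_{l-1}}\phi_2,\qquad l\ge1,\quad i_1,\ldots,i_{l-1}\in\{0,1\},\]
as $\gamma_1,\gamma_2,\ldots$ in order of length. The length of $\gamma_j$ is $l_j=\lfloor\log_2j\rfloor+1$. None of these words is a prefix of another, and the sets $\phi_i(\Omega)$ are pairwise disjoint subsets of $\Omega$. Hence the sets $\gamma_j(\Omega)$ are pairwise disjoint. Moreover,
\begin{equation}\label{e:place}
\gamma_j(J'+n)\subset[0.2,0.8]+\sigma^{l_j}(n).
\end{equation}

Now let $h_1,\ldots,h_{d-1}$ and the words $w_j$ be given, and write $h_{i,m}$ for the components of $h_i$. By induction on the depth of $m\in\Z$, we define a diffeomorphism $a_m$ supported in $[0.2,0.8]+m$, and diffeomorphisms $f_{j,m}$, $j\ge1$, supported in $J+m$. First put
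\[a_m=\prod_{(j,n)\,:\,\sigma^{l_j}(n)=m}\gamma_jf_{j,n}\gamma_j^{-1}.\]
Each $n$ which occurs has smaller depth than $m$, so $f_{j,n}$ is already defined. The product is finite, since $l_j$ is at most the depth of $m$ and $j$ determines $n$. At depth zero it is empty, and $a_m$ is the identity. The factors have disjoint supports, which lie in $[0.2,0.8]+m$ by~\eqref{e:place}.

For each $j$, the diffeomorphism $w_j(h_{1,m},\ldots,h_{d-1,m},a_m)$ is now defined. It is supported in $[0.1,0.9]+m$, a compact subset of the interior of $J+m$. We may therefore choose four diffeomorphisms supported in $J+m$ such that
\[w_j(h_{1,m},\ldots,h_{d-1,m},a_m)=[f_{4j-3,m},f_{4j-2,m}]\,[f_{4j-1,m},f_{4j,m}].\]
This completes the induction.

Let $a\in\PP_{0.2}$ have components $a_m$, and let $f_j\in\PP_{0.05}$ have components $f_{j,m}$. Comparing components gives
\begin{equation}\label{e:word}
w_j(h_1,\ldots,h_{d-1},a)=[f_{4j-3},f_{4j-2}]\,[f_{4j-1},f_{4j}].
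\end{equation}
On $\gamma_j(\Omega)$, the map $a$ agrees with $\gamma_jf_j\gamma_j^{-1}$. Thus $\gamma_j^{-1}a\gamma_j=f_je_j$, where $e_j$ fixes $\Omega$ pointwise. As $\beta_1$ and $\beta_2$ are supported in $\Omega$, they commute with $e_j$, and so
\[[f_j,\beta_i]=[\gamma_j^{-1}a\gamma_j,\beta_i].\]
The right side is a word of length at most $4l_j+4$ in $\Phi\cup\{a\}$. By~\eqref{e:double}, the element in~\eqref{e:word} has length at most $8(4l_{4j}+4)\le32\log_2j+128$.
\end{proof}

Theorem~\ref{t:main} follows from Theorem~\ref{t:banach}, which we can now prove.

\begin{proof}[Proof of Theorem~\ref{t:banach}]
Let $\Lambda\le\DiffR$ be countable. Le Roux and Mann~\cite[Theorem 1.2]{LM} proved that every countable subset of $\DiffR$ lies in a finitely generated subgroup. We may thus assume that $\Lambda$ is finitely generated and, by Lemma~\ref{l:frag}, that its elements have bounded displacement. Let $\Phi$ be as in Lemma~\ref{l:store}. Using Lemma~\ref{l:frag} again, choose finite sets
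\[K_0\subset\PP_{0.2},\qquad C\subset\tau^{-1}\PP_{0.2}\tau\]
such that $\langle K_0\cup C\rangle$ contains $\Lambda$, $\Phi$ and $\tau$.

Choose a diffeomorphism $g$ which commutes with integer translations, is supported in $([0.1,0.4]\cup[0.6,0.9])+\Z$, and satisfies
\[g^{-1}([0.2,0.8])=[1/3,2/3].\]
Both $g$ and $\tau g\tau^{-1}$ belong to $\PP_{0.1}$. We can therefore write
\[K_0\cup\{g\}\cup\tau(C\cup\{g\})\tau^{-1}=\{h_1,\ldots,h_{d-1}\}\subset\PP_{0.1}.\]
Take the words $w_j\in\F_d$ from Lemma~\ref{l:words}, and then take $a\in\PP_{0.2}$ from Lemma~\ref{l:store}. We define
\[h_d=a,\qquad K=K_0\cup\{a\},\qquad S=K\cup C\cup\{g\},\qquad G=\langle S\rangle.\]
The group $G$ contains $\Lambda$. It also contains $\Phi\cup\{a\}$, so $h_1,\ldots,h_d$ satisfy the word length hypothesis of Lemma~\ref{l:words}. For $i\ge1$, the elements of $g^{-i}Kg^i$ are supported in $[1/3,2/3]+\Z$, while those of $C$ are supported in the disjoint set $[-0.3,0.3]+\Z$. Hence the commutation hypothesis of Lemma~\ref{l:patch} holds as well.

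Consider a uniformly bounded affine action of $G$ on a super-reflexive space $X$, with linear part $\pi$. By a theorem of Pisier~\cite{Pisier}, $X$ has an equivalent norm $\norm{\cdot}_0$ satisfying~\eqref{e:power} with some constants $c_0$ and $p$. Let $b$ bound the operator norms of the maps $\pi(h)$ for this norm. As in~\cite{BFGM}, we pass to the equivalent norm
\[\norm v=\sup_{h\in G}\norm{\pi(h)v}_0,\]
for which the action is isometric. Since $\norm{\pi(h)(v-w)}_0\ge\norm{v-w}/b$ for every $h$, this norm satisfies~\eqref{e:power} with $c=c_0b^{-p}$.

Let $L$ and $\theta$ be given by Lemma~\ref{l:words}, with $L$ increased so that $L\ge\abs\tau_S$. Let $c_1$ be as in Lemma~\ref{l:patch}. Fix an integer $k$ so large that $R=\lceil k^{3p}\rceil$ satisfies
\[\theta^kR^2\le1\qquad\text{and}\qquad k\ge6c_1L.\]
We claim that for each $x\in X$ there is $x'\in X$ with
\begin{equation}\label{e:half}
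\disp_S(x')\le\tfrac12\disp_S(x),\qquad\norm{x'-x}\le5Lk^2\disp_S(x).
\end{equation}

We may assume that $r=\disp_S(x)$ is positive. Put $\Delta=3Lk^2r$. Let $z$ be the point given by Lemma~\ref{l:words}, and put $y=\tau^{-1}z$. Then
\[\norm{y-x}\le\norm{z-x}+\norm{\tau^{-1}x-x}\le2Lk^2r,\]
and so $\norm{y-z}\le\Delta$. The set $\{h_1,\ldots,h_d\}$ contains both $K\cup\{g\}$ and $\tau(C\cup\{g\})\tau^{-1}$. It follows that $\disp_{K\cup\{g\}}(z)$ and $\disp_{C\cup\{g\}}(y)$ are at most
\[Lk\theta^kr\le\Delta/R^2.\]
Lemma~\ref{l:patch} gives a point $x'$ with $\norm{x'-y}\le\Delta$ and
\[\disp_S(x')\le c_1\Delta k^{-3}=3c_1Lr/k\le r/2.\]
This proves~\eqref{e:half}.

Starting from any point and applying~\eqref{e:half} repeatedly, we obtain a Cauchy sequence along which $\disp_S$ tends to zero. Its limit is fixed by $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:one}]
For $M=\R$, apply Theorem~\ref{t:main} to the group of integer translations. Otherwise $M$ is diffeomorphic to the circle, to $[0,1]$ or to $[0,1)$. Kazhdan groups are finitely generated and have finite abelianization, and property (T) passes to subgroups of finite index~\cite{BHV}. In particular, we need only consider actions which preserve orientation. On the circle, the group is finite by~\cite{Navas02}. In the other two cases it is trivial, since a nontrivial finitely generated group of $C^1$ diffeomorphisms of $[0,1)$ maps onto $\Z$ by Thurston stability~\cite{ThurstonStab}.
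\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:plane}]
To $f\in\DiffR$ associate its cotangent lift
\[(x,y)\mapsto\bigl(f(x),\,y/f'(x)\bigr).\]
This defines a faithful smooth action of $\DiffR$ on $\R^2$ with Jacobian one. We restrict it to an infinite Kazhdan subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:dense}]
There are countably many finitely generated right-angled Artin groups, and each is isomorphic to a subgroup of $\DiffR$ by~\cite[Theorem 1]{BKK}. The compact-open $C^\infty$ topology is separable. We apply Theorem~\ref{t:main} to the group generated by a countable dense set and one copy of each of these groups.
\end{proof}

\end{document}
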